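\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\jy}{\langle y\rangle}
\allowdisplaybreaks

\begin{document}
\title[Implosion for the Euler-alignment system]{Finite-time implosion for the Euler-alignment system with pressure}
\author{Claude}
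\date{Autonomous unpublished manuscript}

\begin{abstract}
The compressible Euler equations with a strongly singular velocity alignment of order $\alpha\in(0,2)$ are globally well-posed for small smooth data. We show that this fails for large data, even when $\alpha\ge1$. In dimension $N\in\{2,3,4\}$, for every $\alpha<\sqrt N$ and every sufficiently large adiabatic exponent, we construct smooth solutions without vacuum whose density and velocity become infinite in finite time. The data are compactly supported perturbations of the constant state and have arbitrarily small energy. In four dimensions this covers every $\alpha\in(0,2)$. In two and three dimensions we obtain blow-up for every $\alpha\in(0,2)$ under the classical hard-sphere pressure laws.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about large smooth solutions of the Euler-alignment system in $\R^N$,
\begin{equation}\label{EAS}
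\begin{cases}
\partial_t\rho+\Div(\rho u)=0,\\
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P(\rho)=\rho\,\cA(\rho,u),\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$. The standard pressure law is
\begin{equation}\label{power}
P(\rho)=\rho^\gamma,\qquad\gamma>1,
\end{equation}
and the agents align their velocities through a strongly singular communication protocol:
\begin{equation}\label{align}
\cA(\rho,u)(x)=\mu\ \mathrm{p.v.}\!\int_{\R^N}\frac{u(x+h)-u(x)}{|h|^{N+\alpha}}\,\rho(x+h)\,\dd h,\qquad\mu>0,\quad\alpha\in(0,2).
\end{equation}
For constant $\rho$, this is a negative multiple of $(-\Delta)^{\alpha/2}u$. In the Burgers equation such a term prevents singularities exactly when $\alpha\ge1$ \cite{KNS}. The alignment \eqref{align} can do better, since it strengthens where the density accumulates. Without pressure, all smooth non-vacuum periodic data are globally regular for every $\alpha\in(0,2)$ in one dimension \cite{DKRT,ST}. Tan and Xue \cite{TX} recently extended this to unidirectional flows with $\alpha<1$. Breakdown was found in the presence of vacuum \cite{Tan}, and for regular protocols, see e.g.\ \cite{CT}.

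With pressure, the large-data theory of Constantin, Drivas and Shvydkoy \cite{CDS} is one-dimensional and gives a continuation criterion for $\alpha\in(\frac53,2)$. In higher dimensions, global solutions have been constructed near a constant state: by Chen, Tan and Tong \cite{CTT} on the torus, by Bai, Miao, Tan and Xue \cite{BMTX} in $\R^N$ for $\alpha\in(1,2)$, by Bai, Tan and Xue \cite{BTX} in $\R^N$ for $\alpha\in(0,1]$, and by Choi and Jung \cite{CJ} uniformly in the Mach number.

These works leave a basic question: is the smallness needed? One might hope that it is not when $\alpha\ge1$, and to our knowledge no singularity of \eqref{EAS} from smooth non-vacuum data has been constructed in this range. Our first result answers the question. By the energy we mean
\[
\int_{\R^N}\Big(\frac12\rho|u|^2+\rho\int_1^\rho\frac{P(\varrho)-P(1)}{\varrho^2}\,\dd\varrho\Big)\dd x .
\]

\begin{theorem}[Implosion]\label{thm:power}
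Consider \eqref{EAS}--\eqref{align} with any $\mu>0$ in one of the following cases:
\begin{enumerate}
\item $N\in\{2,3,4\}$, $0<\alpha<\sqrt N$, and $\gamma\ge\gamma_0(N,\alpha)$;
\item $N=3$, $\gamma>3$, and $0<\alpha<\alpha_0(\gamma)$, where $\alpha_0(\gamma)\in(1,2)$.
\end{enumerate}
For every $\varepsilon>0$ there are radial data $(\rho_0-1,u_0)\in C_c^\infty(B_\varepsilon)$, with $\rho_0>0$ and energy less than $\varepsilon$, whose smooth solution has a finite lifespan $T$. The density has a positive lower bound on $[0,T)\times\R^N$, and for some $r>1$,
\[
\|u(t)\|_{L^\infty}\sim(T-t)^{-\frac{r-1}r},\qquad
\rho(t,0)\sim\|\rho(t)\|_{L^\infty}\sim(T-t)^{-\frac2{\gamma-1}\frac{r-1}r}.
\]
\end{theorem}

\begin{remark}
For $N=4$, no order $\alpha\in(0,2)$ guarantees global regularity. Adding inactive variables gives the same conclusion on $\R^4\times\mathbb T^{d}$ for any $d$. For $N=2,3$, the theorem includes the critical order $\alpha=1$ and the ranges $1<\alpha<\sqrt2$ and $1<\alpha<\sqrt3$ respectively.
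\end{remark}

In the physical dimensions we reach the whole range of $\alpha$ when the agents have a finite size. Consider a hard-sphere pressure with packing density $\rho_m>1$,
\begin{equation}\label{hard}
P(\rho)=\frac{p(\rho)}{(\rho_m-\rho)^{\beta}},\qquad p\in C^\infty((0,\rho_m]),\quad p(\rho_m)>0,\quad P'>0 .
\end{equation}

\begin{theorem}[Jamming]\label{thm:hard}
Let $N=2$ and $\beta\ge\frac32$, or $N=3$ and $\beta\ge3$. Let $\mu>0$ and $\alpha\in(0,2)$ with
\[
\alpha^2<\frac{N(\beta+1)-2}{\beta-1}.
\]
For every $\varepsilon>0$, the system \eqref{EAS}, \eqref{align}, \eqref{hard} has radial data $(\rho_0-1,u_0)\in C_c^\infty(B_\varepsilon)$, with $\frac12<\rho_0<\rho_m$ and energy less than $\varepsilon$, whose smooth solution has a finite lifespan $T$. It satisfies $\rho>\frac12$, and $\rho(t,0)\to\rho_m$ and $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\end{theorem}

\begin{remark}
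Every $\alpha\in(0,2)$ is allowed if $N=2$, $\frac32\le\beta\le2$, or $N=3$, $3\le\beta\le5$. This includes the scaled-particle law for discs ($\beta=2$, \cite{HFL}) and the Carnahan--Starling law for spheres ($\beta=3$, \cite{CS}). For the power law with $N=2,3$, we do not settle the cases $\sqrt N\le\alpha<2$, or $\gamma\le3$ with $\alpha\ge1$.
\end{remark}

The mechanism is as follows. In a self-similar implosion of the Euler equations at the scale $(T-t)^{1/r}$, the alignment acts at the rate $\rho\,(T-t)^{-\alpha/r}$. For the power law, this is negligible against $(T-t)^{-1}$ when
\begin{equation}\label{condition}
\alpha<r-\ell(r-1),\qquad\ell=\tfrac2{\gamma-1}.
\end{equation}
The right side exceeds $1$ exactly when $\gamma>3$. In that case the sound speed grows faster than the density, and the pressure outruns the alignment.

Smooth implosions were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2}. The scheme of treating dissipation as a perturbation and removing finitely many unstable modes by Brouwer's theorem comes from their work. It was developed in \cite{BCG,CGSS}, and in \cite{CLZ} for viscosities $\rho^\delta$ with $\delta<\frac12$. Energy weights adapted to the outgoing flow appear in \cite{CCSV}. In the Navier--Stokes results, compression makes the kinematic viscosity small. Here it makes the dissipation large. Moreover, $\cA$ couples all scales and contains $\alpha$ derivatives of $\rho$.

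We need profiles with $r$ as large as possible. For the power law with $N=2,3$ and generic $\gamma$, such profiles were found in \cite{MRRS1} under a numerically checked non-degeneracy condition. We give a short construction, without computer assistance, which covers all large $\gamma$, $N=4$, and the law \eqref{hard}. It uses two known features of a saddle-node with a divergent center manifold: the mismatch of separatrices, see Rousseau \cite{Rou}, and the flapping of the analytic invariant curve, see \cite{MRRS1} and Kristiansen and Szmolyan \cite{KS}. Only case (2) of Theorem \ref{thm:power} uses a profile from the literature, namely the one of \cite{BCG}.

Section \ref{sec:pre} collects the local theory and two auxiliary estimates. The profiles are constructed in Section \ref{sec:prof}. Section \ref{sec:blow} shows that they persist under alignment and proves both theorems. The appendix contains the saddle-node lemma.

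\section{Preliminary}\label{sec:pre}
Throughout, $2\le N\le4$. Let $c=\sqrt{P'(\rho)}$ be the sound speed. We treat the two pressure laws together by setting
\[
\begin{array}{llll}
\text{for \eqref{power}:}&z=c,&m=1,&\ell=\ell_*=\frac2{\gamma-1};\\[1mm]
\text{for \eqref{hard}:}&z=\ell_*^{-1}\int_{1/2}^\rho c(\varrho)\varrho^{-1}\dd\varrho,\quad&m=\frac{\beta+1}{\beta-1},\quad&\ell=0.
\end{array}
\]
In the second case, $c$ and $z$ behave like $(\rho_m-\rho)^{-(\beta+1)/2}$ and $(\rho_m-\rho)^{-(\beta-1)/2}$, and we choose $\ell_*>0$ so that $c/z^m\to1$ as $z\to\infty$. In both cases $c$ and $\rho$ are smooth functions of $z\in(0,\infty)$. There is $\sigma>0$ such that, for $z$ bounded away from $0$ and all $j\ge0$,
\begin{equation}\label{eos}
|(z\partial_z)^j(c-z^m)|+|\ell_*-\ell|z\lesssim z^{m-\sigma},\qquad\rho\sim z^\ell,\qquad|(z\partial_z)^j\rho|\lesssim z^\ell .
\end{equation}
With $v=u/\ell_*$ and $V=(z,v)$, system \eqref{EAS} becomes
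\begin{equation}\label{sym}
\partial_tV+\ell_*v\cdot\nabla V+c(z)\,\sS\cdot\nabla V=(0,\cA(\rho,v)),\qquad\sS\cdot\nabla V=\sS_j\partial_jV\triangleq(\Div v,\nabla z).
\end{equation}
The matrices $\sS_j$ are symmetric, and $\sS_r\triangleq\sS_jx_j/|x|$ has norm one. We write $V_\infty$ for the state $(\rho,u)=(1,0)$. We call $V$ radial if $z=z(|x|)$ and $v=v_r(|x|)x/|x|$.

\begin{proposition}\label{prop:local}
If $V_0-V_\infty\in H^\infty$ and $\inf z_0>0$, then \eqref{sym} has a unique maximal solution with $V-V_\infty\in C([0,T^*);H^\infty)$. It depends continuously on the data, and it is radial if the data are. If $T^*<\infty$, then $\|V-V_\infty\|_{H^8}+\|1/z\|_{L^\infty}$ is unbounded.
\end{proposition}

For the power law, existence, uniqueness and continuation are in \cite[Theorem 2.1]{CTT}. That energy argument uses only the symmetric form \eqref{sym} and the smoothness of $c(z)$ and $\rho(z)$, so it applies to \eqref{hard} as well. Continuous dependence follows by interpolation from the $L^2$ estimate for a difference of solutions, for which one uses \eqref{bil} below.

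The next lemma treats the short-range part of the alignment. Let $k$ be even and compactly supported, with $0\le k(h)\le\mu|h|^{-N-\alpha}$. Put $\delta_hv=v(\cdot+h)-v$ and
\[
\cA_k(g,v)=\mathrm{p.v.}\!\int k(h)\,g(\cdot+h)\,\delta_hv\,\dd h,\qquad[v]^2=\iint k(h)|\delta_hv|^2\,\dd h\,\dd x .
\]

\begin{lemma}[Alignment estimates]\label{lem:align}
We have
\begin{equation}\label{bil}
\Big|\int\cA_k(g,v)\varphi\,\dd x\Big|\lesssim\min\big\{\|g\|_{W^{1,\infty}}\|v\|_{H^1},\ \|g\|_{L^2}\|v\|_{W^{2,\infty}}\big\}\big(\|\varphi\|_{L^2}+[\varphi]\big).
\end{equation}
Let $K\ge8$, let $v=v_1+v_2$ be smooth, and suppose that $\rho\ge1/M$ on $\supp\zeta+\supp k$ and
\[
\|\zeta\|_{W^{1,\infty}}+\|\rho\|_{L^\infty}+\|\nabla\rho\|_{H^{K-1}}+\|v_1\|_{H^{K+1}}+\|v_2\|_{H^K}\le M .
\]
Then
\begin{equation}\label{coer}
\|\cA_k(\rho,v)\|_{H^{K-2}}\le C(M),\qquad\int\zeta^2\,\nabla^K\cA_k(\rho,v)\cdot\nabla^Kv_2\,\dd x\le C(M).
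\end{equation}
\end{lemma}

\begin{proof}
Write $L_kv=\cA_k(1,v)$. The change of variables $(x,h)\mapsto(x+h,-h)$ gives
\begin{align}
\int\cA_k(g,v)\varphi&=-\iint k\,g\,\delta_hv\,\delta_h\varphi-\int g\,\varphi\,L_kv\notag\\
&=-\frac12\iint k\,g\,\delta_hv\,\delta_h\varphi+\frac12\iint k\,\varphi\,\delta_hv\,\delta_hg.\label{form}
\end{align}
Since $\int k|h|^2<\infty$, the first line gives the second bound in \eqref{bil}, and the second line gives the first. The first estimate in \eqref{coer} follows from $\cA_k(\rho,v)=L_k(\rho v)-vL_k\rho$ and $\|L_kf\|_{L^2}\lesssim\|\nabla^2f\|_{L^2}$.

Let $w=\nabla^Kv_2$ and $\varphi=\zeta^2w$, so that $[\varphi]\lesssim[\zeta w]+1$. We expand $\nabla^K\cA_k(\rho,v)$ into terms $\cA_k(\nabla^i\rho,\nabla^{K-i}v)$. For $1\le i\le K/2$, and for $\cA_k(\rho,\nabla^Kv_1)$, we use the first bound in \eqref{bil}. For $i>K/2$ we use the second. As $H^3\subset L^\infty$, these terms contribute at most $C([\zeta w]+1)$. For the remaining term $\cA_k(\rho,w)$ we use \eqref{form} and
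\[
\delta_hw\cdot\delta_h(\zeta^2w)=|\delta_h(\zeta w)|^2-(\delta_h\zeta)^2w\cdot w(\cdot+h),\qquad\zeta\,\delta_hw=\delta_h(\zeta w)-w(\cdot+h)\,\delta_h\zeta .
\]
It contributes at most $-\frac1{2M}[\zeta w]^2+C([\zeta w]+1)$. The sum is bounded above.
\end{proof}

In the radial class, the leading commutator is a multiplication operator.

\begin{lemma}[Commutator estimate]\label{lem:comm}
Let $f$, the vector field $a$ and the function $a_0$ be smooth and radial, and let $\mathcal T=a\cdot\nabla+a_0\,\sS\cdot\nabla$. With primes denoting radial derivatives,
\[
\big|\nabla^K\mathcal Tf-\mathcal T\nabla^Kf-K(a_r'+a_0'\sS_r)\nabla^Kf\big|\le C_K\sum_{j=2}^K|\nabla^j(a,a_0)|\,|\nabla^{K+1-j}f| .
\]
\end{lemma}

\begin{proof}
The tensor $g=\nabla^{K-1}f$ is equivariant under rotations, so $x_i\partial_jg=x_j\partial_ig+O(|g|)$. Consequently
\[
\partial_ia_j\,\partial_jg=a_r'\,\partial_ig+O(|\nabla^2a||g|),\qquad\partial_ia_0\,\partial_jg=\partial_ja_0\,\partial_ig+O(|\nabla^2a_0||g|).
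\]
We apply this to the $K$ terms in the Leibniz rule with exactly one derivative on a coefficient.
\end{proof}

\section{Self-similar profiles}\label{sec:prof}
For $r>1$, put
\[
G=\frac{r-1}m,\qquad\tau=T-t,\qquad y=\frac x{\tau^{1/r}},\qquad\xi=|y| .
\]
By \eqref{eos}, the leading part of the left side of \eqref{sym} for large $z$ is $\partial_tV+\ell v\cdot\nabla V+z^m\sS\cdot\nabla V$. Here either $m=1$ or $\ell=0$. This expression vanishes on $\bar V=\tau^{-G/r}\Phi(y)$, $\Phi=(Z,U)$, if
\begin{equation}\label{profile}
(G+y\cdot\nabla)\Phi+r\big(\ell U\cdot\nabla\Phi+Z^m\sS\cdot\nabla\Phi\big)=0 .
\end{equation}
We call a smooth radial solution of \eqref{profile} \emph{admissible} if
\begin{equation}\label{adm}
(2+\ell)G<N,\qquad Z\gtrsim\jy^{-G},\qquad|\nabla^j\Phi|\lesssim\jy^{-G-j}\quad(j\ge0),
\end{equation}
and the Mach number $\cM=(\xi/r+\ell U_r)/Z^m$ satisfies $\cM'>0$ wherever $\cM\le1$. Then $\cM$ increases from $0$ to $1$ on an interval $[0,\xi_s]$, and $\cM>1$ for $\xi>\xi_s$.

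Set $\kappa=1-1/m$, which is $0$ for \eqref{power} and $2/(\beta+1)$ for \eqref{hard}, and let
\[
r_*=\sqrt{\frac{N-\kappa}{1-\kappa}} .
\]

\begin{proposition}\label{prop:profile}
Let $N=2$, $0\le\kappa\le\frac45$, or $N=3$, $0\le\kappa\le\frac12$, or $N=4$, $\kappa=0$. For any $r_0<r_*$, there is an admissible profile with $\ell=0$ and $r\in(r_0,r_*)$. If $m=1$, the same holds for every sufficiently small $\ell>0$.
\end{proposition}

\subsection{The phase plane}
A dot denotes $\xi\partial_\xi$. Write
\[
Z^m=\frac{\xi\sqrt\Sigma}r,\qquad U_r=-\frac{ZW}{\sqrt\Sigma},\qquad Y=\frac{\dot Z}Z,\qquad h=1-\ell W .
\]
Then $\cM=h/\sqrt\Sigma$, and \eqref{profile} becomes
\begin{equation}\label{ode}
\begin{gathered}
\dot\Sigma=2\Sigma(mY-1),\qquad\dot W=G-NW+\big(h+(m-1)W\big)Y,\\
(\Sigma-h^2)Y=GW+h\big(G-(N-1)W\big).
\end{gathered}
\end{equation}
In the variables $(1/\Sigma,W)$, the point $(0,G/N)$ is a saddle with eigenvalues $2$ and $-N$. On its unstable branch with $\Sigma>0$, which we call the \emph{inner orbit}, $\xi^2\Sigma$ and $W$ are analytic functions of $\xi^2$, and the former is positive. Thus $\Phi$ is smooth at $y=0$, with $Z(0)>0$ and $\cM'(0)>0$.

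In the variables $(\sqrt\Sigma,W)$, the origin is a sink with linear part $-r\,\mathrm{Id}$. On an orbit with $\Sigma>0$ that converges to it, $\xi^r\sqrt\Sigma$ and $\xi^rW$ are analytic functions of $\xi^{-r}$, and the former has a positive limit. This gives the bounds on $\Phi$ in \eqref{adm}. We therefore have to continue the inner orbit smoothly through the sonic line $\Sigma=h^2$ and into this sink.

Let $\ell=0$ and $1<r\le r_*$. Then $G=(1-\kappa)(r-1)\le\frac{N-1}{r+1}$. In particular $2G<N$ and $M\triangleq N-1-G>0$. Put
\[
q=\Sigma-1,\qquad\psi=1-mY=\dot\cM/\cM .
\]
The last equation of \eqref{ode} reads $qY=G-MW$. It determines $W$ from $(q,\psi)$, and differentiating it gives
\begin{equation}\label{qpsi}
\dot q=-2(1+q)\psi,\qquad q\dot\psi=Q(\psi)+qH(\psi),
\end{equation}
where
\begin{gather*}
Q(\psi)=2\psi^2-Q_1\psi+Q_0,\qquad Q_1=N+2-r+2\kappa(r-1),\qquad Q_0=N-\kappa-(1-\kappa)r^2,\\
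H(\psi)=(1-\psi)(H_0-H_2\psi),\qquad H_0=N-\kappa,\qquad H_2=2-\kappa,\qquad H_1\triangleq H_0+H_2 .
\end{gather*}
We have $Q(1)=-(r-1)(1+G)<0$. For $r<r_*$, the roots of $Q$ thus satisfy $0<\psi_-<1<\psi_+$.

We use $\delta=Q_0/H_0$ as the parameter; it decreases to $0$ as $r\uparrow r_*$. For small $\delta>0$, the point $(q,\psi)=(-\delta,0)$ is a saddle of \eqref{qpsi}, which merges with the sonic point $(0,\psi_-)$ as $\delta\to0$. The substitution $\psi=(q+\delta)\zeta$ gives
\begin{equation}\label{zeta}
q(q+\delta)\frac{\dd\zeta}{\dd q}=f(q,\zeta,\delta)\triangleq\frac{Q_1+H_1q-H_0/\zeta-(2+H_2q)(q+\delta)\zeta}{2(1+q)}-q\zeta .
\end{equation}
At $q=\delta=0$, the function $f$ vanishes at $\zeta=H_0/Q_1$, and $f_\zeta>0$ there.

\subsection{Divergence of the center manifold}
\begin{lemma}\label{lem:div}
For $(N,\kappa)$ as in Proposition \ref{prop:profile} and $\delta=0$, equation \eqref{zeta} has no solution that is analytic at $q=0$ with $\zeta(0)=H_0/Q_1$.
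\end{lemma}

\begin{proof}
At $r=r_*$ we have
\[
Q_1=2+\frac{(r-1)(r+N)}{r+1},\qquad H_2=\frac{r^2+N-2}{r^2-1}.
\]
We claim that $\theta\triangleq2/Q_1$ satisfies
\begin{equation}\label{theta}
\tfrac12\le\theta<1,\qquad\theta>\tfrac12\ \text{ if }N=2,\qquad\theta H_0\le H_2 .
\end{equation}
Indeed, $\theta\ge\frac12$ means $r^2+(N-3)r\le N+2$. Our hypotheses give $r\le\sqrt6$, $r\le\sqrt5$ and $r=2$ for $N=2,3,4$, and the first two assertions follow. The last one means
\[
(r+N)(r^2+N-2)-2(N-2)(r+1)^2\ge0 .
\]
The left side is positive for $N=2$, equals $(r-1)(r^2+2r-1)$ for $N=3$, and vanishes for $N=4$.

Put $\omega=q\psi$ and $X=q-\theta\omega$. After multiplication by $q$, the vector field \eqref{qpsi} has the components
\[
-\theta\big(H_0X^2+(Q_1-a_1)X\omega+(2-a_2)\omega^2\big),\qquad-Q_1\omega+H_0X^2-a_1X\omega-a_2\omega^2
\]
in the coordinates $(X,\omega)$, where
\[
a_1=H_1-2\theta H_0,\qquad a_2=2-(1-\theta)(H_2-\theta H_0).
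\]
By \eqref{theta}, $a_2\le2$. Since $H_1\le2H_0$, with equality only for $N=2$, we also have $a_1<2\theta H_0$. Finally, $\theta(H_1-2\theta H_0)$ is decreasing in $\theta\ge\frac12$, so $\theta a_1\le H_2/2\le1$.

An analytic solution would give a convergent invariant curve $\omega=\sum_{n\ge2}\omega_nX^n$. Its coefficients satisfy $\omega_2=H_0/Q_1>0$ and, for $n\ge3$,
\[
Q_1\omega_n=\big(\theta H_0(n-1)-a_1\big)\omega_{n-1}+\Big(\frac{(2-\theta a_1)n}2-a_2\Big)(\omega^2)_n+\frac{\theta(2-a_2)(n+1)}3(\omega^3)_{n+1}.
\]
Here $(\cdot)_n$ is the coefficient of $X^n$, and $(\omega^2)_3=0$. By induction, the first term on the right is positive and the others are nonnegative. Hence $\omega_n/\omega_{n-1}\to\infty$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:profile}}
In Steps 1--3 we take $\ell=0$.

\smallskip\noindent\textbf{Step 1}: The inner orbit. It starts with $\psi$ slightly below $1$, because $G-MG/N>0$. For $q>0$ we have $\dot\psi<0$ at $\psi=1$ and $\dot\psi>0$ at $\psi=\psi_-$. So the orbit stays in the strip $\psi_-<\psi<1$, and $q$ decreases to $0$ at a finite value of $\xi$. Since $Q<0$ on $(\psi_-,1]$, equation \eqref{qpsi} forces $\psi\to\psi_-$ as $q\to0$. The orbit thus defines a solution $\zeta_+$ of \eqref{zeta} for $q>0$, which depends continuously on $\delta$.

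\smallskip\noindent\textbf{Step 2}: The sonic point. Let $\zeta_*$ be the solution of \eqref{zeta} which is analytic at $q=-\delta$. It describes the stable manifold of the saddle $(-\delta,0)$. By Lemma \ref{lem:div}, we may apply Lemma \ref{lem:sn} to $\zeta-H_0/Q_1$. The exponent $k$ there equals $\psi_+/\psi_--1$. We obtain a compact interval $I\subset(r_0,r_*)$ of values of $r$ with the following properties:
\begin{itemize}
\item $\psi_+/\psi_-\notin\mathbb N$ on $I$, so there is a unique solution $\zeta_a$ analytic at the sonic point;
\item $\zeta_a>\zeta_*$ for small $q<0$, for every $r\in I$;
\item for small $q>0$, $\zeta_+-\zeta_a$ has opposite signs at the two ends of $I$.
\end{itemize}
Therefore $\zeta_+=\zeta_a$ for some $r\in I$. As $\dot q=-2\psi_-\ne0$ at the sonic point, the corresponding profile is analytic across it.

\smallskip\noindent\textbf{Step 3}: The outer orbit. For any $r\in I$, follow $\zeta_a$ into $q<0$, where
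\[
\dot\psi=q^{-1}\big(H_0(q+\delta)-(Q_1+H_1q)\psi+(2+H_2q)\psi^2\big).
\]
Since $2+H_2q\ge0$ for $q\ge-1$, a positive $\psi$ cannot blow up. The orbit lies above the stable manifold of the saddle, so it crosses $q=-\delta$ with $\psi>0$. For $q<-\delta$ we have $\dot\psi>0$ at $\psi=0$. Hence $\psi$ stays bounded away from zero, and $q\to-1$ exponentially in $\log\xi$. At $q=-1$,
\[
\dot\psi=(r-\psi)\big(\kappa\psi+(1-\kappa)r\big),
\]
and the correction to the coefficient of $\psi^2$ for $q>-1$ is negative. So $\psi$ is bounded and tends to $r$, which means $(\Sigma,W)\to(0,0)$. As $\psi>0$ throughout, the profile of Step 2 is admissible.

\smallskip\noindent\textbf{Step 4}: Small $\ell$ for $m=1$. Multiplying \eqref{ode} by $\Sigma-h^2$ gives a polynomial vector field, analytic in $(r,\ell)$. For $\ell=0$ and $r\in I$, the sonic point $(1,G/M)$ is a simple solution of
\[
\Sigma=h^2,\qquad GW+h\big(G-(N-1)W\big)=0 .
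\]
It is a nonresonant node with eigenvalues $-2\psi_\pm$, and $\zeta_a$ is its analytic invariant curve tangent to the weak direction. By Poincar\'e's linearization theorem, the point and the curve persist for small $\ell$ and depend continuously on $(r,\ell)$. The curve remains transversal to the sonic line, so \eqref{ode} restricts to an analytic nonvanishing field on it.

The inner orbit also depends continuously on $(r,\ell)$. On a fixed line $\Sigma=1+q_0$, with $q_0>0$ small, the difference of the two curves still has opposite signs at the ends of $I$. So they coincide for some $r\in I$. We also need that $\dot\cM/\cM>0$ up to the sonic point, that the outer orbit reaches the sink without returning to $\cM=1$, and that $(2+\ell)G<N$. These conditions are open, and they hold for $\ell=0$ and all $r\in I$. Hence they hold for small $\ell$. \qed

\section{Finite-time blow-up}\label{sec:blow}
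In this section we show that an admissible profile persists under the alignment force.

\begin{proposition}\label{prop:blow}
Let $\Phi$ be an admissible profile, and let $\alpha\in(0,2)$ satisfy $\alpha<r-\ell G$. For $\varepsilon\in(0,1)$ and all sufficiently small $T$, there are radial data with $V_0-V_\infty\in C_c^\infty(B_\varepsilon)$ whose solution exists on $[0,T)$ and satisfies
\[
|v|\lesssim z\sim\min\{1,\tau^{1/r}+|x|\}^{-G},\qquad\tau^{G/r}V(t,\tau^{1/r}y)\to\Phi(y)\quad\text{as }t\to T,
\]
locally uniformly in $y$. Moreover, $|V_0|\le C|x|^{-G}$ on $B_\varepsilon$, with $C$ independent of $\varepsilon$.
\end{proposition}

We fix
\[
\eta=\tfrac13\min\{1,\ \sigma G,\ r-\alpha-\ell G\},\qquad s=-\tfrac1r\log\tau,\qquad s_0=-\tfrac1r\log T .
\]
Constants may depend on $\varepsilon$, but never on $T$.

\subsection{Spectral analysis of the linearized system}
The acoustic speeds in self-similar variables are $c_\pm=\xi/r+\ell U_r\pm Z^m=Z^m(\cM\pm1)$. They are positive for $\xi>\xi_s$. The following weight produces damping for both families at once.

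\begin{lemma}\label{lem:b}
There is a smooth radial function $b\sim\jy$ with $|\nabla^jb|\lesssim\jy^{1-j}$, such that
\begin{equation}\label{damp}
\Big|\frac{\xi b'}b-1\Big|\lesssim\jy^{-r},\qquad d\triangleq\min_\pm\Big(c_\pm'-c_\pm\frac{b'}b\Big)\gtrsim\jy^{-r}.
\end{equation}
\end{lemma}

\begin{proof}
The second condition is convex in $b'/b$, so local choices can be glued by a partition of unity. On a neighborhood of $[0,\xi_s]$ take $b'/b=(Z^m)'/Z^m$, which gives $d=Z^m\cM'>0$. On a compact subset of $(\xi_s,\infty)$, take a sufficiently negative constant. For large $\xi$ we have $c_\pm=\xi/r+O(\xi^{1-r})$ and $c_\pm'=1/r+O(\xi^{-r})$. There we take $b'/b=\xi^{-1}-A\xi^{-1-r}$ with $A$ large.
\end{proof}

For $F=(F_z,F_v)$, the linearization of \eqref{profile} defines the operator
\[
\cL F=-(G+y\cdot\nabla)F-r\big(\ell U\cdot\nabla F+Z^m\sS\cdot\nabla F+\ell F_v\cdot\nabla\Phi+mZ^{m-1}F_z\,\sS\cdot\nabla\Phi\big).
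\]

\begin{lemma}\label{lem:lin}
Let $L>\xi_s$, and let $k$ be a sufficiently large integer. Then $\partial_sF=\cL F$ defines a strongly continuous semigroup $e^{s\cL}$ on the radial subspace $\mathcal X$ of $H^k(B_L)$. There are $\eta'\in(\eta,2\eta)$, $c_1>0$, a finite-rank projection $\Pi$ commuting with $e^{s\cL}$, and an inner product on $\Pi\mathcal X$, such that
\begin{equation}\label{split}
\|e^{s\cL}(1-\Pi)\|\lesssim e^{-\eta's},\qquad\langle\cL p,p\rangle\ge(c_1-\eta')|p|^2\quad\text{for }p\in\Pi\mathcal X .
\end{equation}
\end{lemma}

\begin{proof}
Extend the data radially to $\R^N$, solve the linear symmetric hyperbolic system, and restrict to $B_L$. Since $c_\pm(L)>0$, the boundary terms in every energy identity on $B_L$ are nonpositive. In particular $\|F(s)\|_{L^2(B_L)}\le e^{Cs}\|F(0)\|_{L^2(B_L)}$. This gives uniqueness on $B_L$, and shows that the semigroup does not depend on the extension.

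By Lemmas \ref{lem:comm} and \ref{lem:b},
\[
\frac{\dd}{\dd s}\int_{B_L}b^{2k}|\nabla^kF|^2\le\int_{B_L}(C_1-2krd)\,b^{2k}|\nabla^kF|^2+C_k\|F\|_{H^k}\|F\|_{H^{k-1}},
\]
where $C_1$ is independent of $k$. For large $k$, interpolation and Gronwall's inequality give
\[
\|e^{s\cL}F\|_{H^k}\le Ce^{-s}\|F\|_{H^k}+C(s)\|F\|_{L^2}.
\]
As $H^k(B_L)\subset L^2(B_L)$ is compact, the essential norm of $e^{n\cL}$ is at most $Ce^{-n}$. So the essential spectral radius of $e^\cL$ is at most $e^{-1}$. Choose $\eta'\in(\eta,2\eta)$ so that the circle of radius $e^{-\eta'}$ avoids the spectrum of $e^\cL$, and let $\Pi$ be the Riesz projection for the exterior of this circle. On the finite-dimensional space $\Pi\mathcal X$, the eigenvalues of $\cL$ have real part larger than $-\eta'$. This gives \eqref{split}.
\end{proof}

\subsection{A priori estimates}
Let $0\le\chi\le1$ be a radial cutoff supported in $B_\varepsilon$ and equal to $1$ on $B_{\varepsilon/2}$. Define
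\[
V_a=(z_a,v_a)=\chi\bar V+(1-\chi)V_\infty,\qquad f=(f_z,f_v)=V-V_a,\qquad F(s,y)=\tau^{G/r}f(t,x).
\]
Let $\Theta$ be smooth and nondecreasing, equal to the identity on $[0,1]$, and constant on $[2,\infty)$. The local length scale is
\[
R=\Theta\big(\tau^{1/r}b(y)\big)\sim\min\{1,\tau^{1/r}+|x|\}.
\]
By \eqref{adm} and \eqref{damp},
\[
|\nabla^jR|\lesssim R^{1-j},\qquad|\partial_tR|\lesssim R^{1-r},\qquad z_a\sim R^{-G},\qquad|\nabla^j(V_a,\bar V)|\lesssim R^{-G-j}.
\]
We measure the perturbation by
\[
E_j=\int R^{2j}\Omega^2|\nabla^jf|^2\,\dd x,\qquad D_j=\int R^{2j-r}\Omega^2|\nabla^jf|^2\,\dd x,\qquad\Omega=R^{G-\frac N2-\eta}.
\]
Integration by parts shows that $E_j\le\epsilon E_K+C_\epsilon E_0$ for $j<K$ and any $\epsilon>0$. The same holds for $D_j$.

\begin{proposition}\label{prop:apriori}
There is $L>\xi_s$ with the following property. For every sufficiently large $K$ there are $\delta_0>0$ and a quadratic functional $\cE\sim\sum_{j\le K}E_j$ such that, as long as a radial solution satisfies $\cE\le\delta_0^2$, we have $z\sim R^{-G}$ and
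\begin{gather}
\frac{\dd\cE}{\dd s}\lesssim e^{2\eta s}\|F\|_{L^2(B_L)}^2+e^{-\eta s},\label{ap1}\\
\|\partial_sF-\cL F\|_{H^{K-2}(B_L)}\lesssim e^{-2\eta s}.\label{ap2}
\end{gather}
\end{proposition}

\begin{proof}
Let $K\ge8$ and $\sum_{j\le K}E_j\lesssim\delta_0^2$. The Sobolev inequality on balls of radius comparable to $R$ gives
\begin{equation}\label{sob}
|\nabla^jf|\lesssim\delta_0R^{\eta-G-j},\qquad j\le K-3 .
\end{equation}
For small $\delta_0$ it follows that $z\sim R^{-G}$ and $\rho\sim R^{-\ell G}$. We write \eqref{sym} as
\begin{equation}\label{pert}
\partial_tf+\bar\sA_i\partial_if+\bar\sB f=\mathcal G+(0,\cA(\rho,v)),\qquad\mathcal G=\mathcal R-(\sA_i-\bar\sA_i)\partial_if-(\sB-\bar\sB)f,
\end{equation}
where
\begin{align*}
\sA_i&=\ell_*v_i+c(z)\sS_i,&\sB f&=\ell_*f_v\cdot\nabla V_a+f_z\Big(\int_0^1c'(z_a+\vartheta f_z)\,\dd\vartheta\Big)\sS\cdot\nabla V_a,\\
\bar\sA_i&=\ell\bar v_i+\bar z^m\sS_i,&\bar\sB f&=\ell f_v\cdot\nabla\bar V+m\bar z^{m-1}f_z\,\sS\cdot\nabla\bar V,
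\end{align*}
and $\mathcal R=-\partial_tV_a-\ell_*v_a\cdot\nabla V_a-c(z_a)\sS\cdot\nabla V_a$. In any product arising from the Leibniz and chain rules, all factors but one are controlled by \eqref{sob}. Hence \eqref{eos} and \eqref{profile} give, for $j\le K$,
\begin{equation}\label{coef}
\begin{gathered}
R^j|\nabla^j\bar\sA|+R^{j+1}|\nabla^j\bar\sB|\lesssim R^{1-r},\qquad|\nabla^j\mathcal R|\lesssim R^{3\eta-r-G-j}\mathbf 1_{B_\varepsilon},\\
R^j|\nabla^j(\sA-\bar\sA)|+R^{j+1}|\nabla^j(\sB-\bar\sB)|\lesssim R^{1-r}\Big(R^{3\eta}+\sum_{i\le j}R^{G+i}|\nabla^if|\Big).
\end{gathered}
\end{equation}
The cutoffs $\chi$ and $\Theta$ act only where $R\sim1$, and there the factor $R^{3\eta}$ is no restriction. We divide the rest of the proof into four steps.

\smallskip\noindent\textbf{Step 1}: The error terms. Let $j\in\{0,K\}$, and let $\Omega_j\sim R^j\Omega$ be a weight with $|\nabla\Omega_j|\lesssim\Omega_j/R$. We claim that
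\begin{equation}\label{err}
\int\Omega_j^2\,\nabla^j\big(\mathcal G+(0,\cA(\rho,v))\big)\cdot\nabla^jf\,\dd x\le C\tau^{-1+\eta/r}.
\end{equation}
In the term $(\sA_i-\bar\sA_i)\partial_i\nabla^jf$ we integrate by parts, using the symmetry of the matrices. By \eqref{sob} and \eqref{coef}, the contribution of $\mathcal G$ is then at most a constant times
\[
\sup R^{\eta-r}\sum_{i\le K}E_i+\|R^{2\eta-r-N/2}\|_{L^2(B_\varepsilon)}E_j^{1/2}\lesssim\tau^{-1+\eta/r}.
\]

For the alignment, take a partition $\sum_\lambda\varphi_\lambda^2=1$, indexed by dyadic numbers $\tau^{1/r}\lesssim\lambda\lesssim1$, with $R\sim\lambda$ on $\supp\varphi_\lambda$ and $|\nabla\varphi_\lambda|\lesssim\lambda^{-1}$. For a small constant $c_0$, we still have $R\sim\lambda$ on the $3c_0\lambda$-neighborhood $O_\lambda$ of this support. Rescale by
\[
x=\lambda\tilde x,\qquad\rho=\lambda^{-\ell G}\tilde\rho,\qquad(v,v_a,f_v)=\lambda^{-G}(\tilde v,\tilde v_a,\tilde f_v).
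\]
Then
\begin{equation}\label{piece}
\int\varphi_\lambda^2\Omega_j^2\,\nabla^j\cA(\rho,v)\cdot\nabla^jf_v\,\dd x=\lambda^{-2\eta-\alpha-\ell G}\int\zeta^2\,\nabla^j\cA(\tilde\rho,\tilde v)\cdot\nabla^j\tilde f_v\,\dd\tilde x,
\end{equation}
with $\|\zeta\|_{W^{1,\infty}}\lesssim1$. On $\lambda^{-1}O_\lambda$ we have $\tilde\rho\sim1$, and the norms
\[
\|\nabla\tilde\rho\|_{H^{K-1}},\qquad\|\tilde v_a\|_{H^{K+1}},\qquad\|\tilde f_v\|_{H^K}
\]
are uniformly bounded. For small $\lambda$ this uses that $\lambda^{-1}O_\lambda$ has bounded size. For $\lambda\sim1$ it uses that $V_a=V_\infty$ outside $B_\varepsilon$.

Split the kernel smoothly as $k+k_1$, with $k$ supported in $B_{c_0}$ and $|\nabla^ik_1(h)|\lesssim\langle h\rangle^{-N-\alpha}$. After localizing to $\lambda^{-1}O_\lambda$, Lemma \ref{lem:align} bounds the contribution of $k$ to the last integral in \eqref{piece} from above by a constant. The long-range part is
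\[
k_1*(\tilde\rho\tilde v)-\tilde v\,(k_1*\tilde\rho),
\]
and we put all derivatives of the convolutions on $k_1$. We have $\rho\lesssim R^{-\ell G}$ and $|\rho v|\lesssim R^{-(1+\ell)G}$. Also $(1+\ell)G<N$ by \eqref{adm}, and
\[
\int\lambda^\alpha\big(\lambda+|x-x'|\big)^{-N-\alpha}R(x')^{-p}\,\dd x'\lesssim\lambda^{-p}\qquad(x\in O_\lambda,\ 0\le p<N).
\]
So both convolutions and all their derivatives are bounded on $\lambda^{-1}O_\lambda$. For $\lambda\sim1$ we note in addition that $\rho v$ is bounded in $L^1+L^2$. In all cases, the long-range part is bounded in $H^K(\lambda^{-1}O_\lambda)$.

Thus \eqref{piece} is at most $C\lambda^{-2\eta-\alpha-\ell G}\lesssim\lambda^{\eta-r}$. Summing over $\lambda$ proves \eqref{err}.

\smallskip\noindent\textbf{Step 2}: $L^2$-estimate. Take $\Omega_0^2=\Omega^2\exp(A\jy^{-r})$, and put $\varpi=\tau^{-1}\jy^{-r}$. Then
\[
\varpi\lesssim R^{-r}\lesssim\varpi+1,\qquad\partial_t\jy^{-r}=-\varpi\frac{|y|^2}{\jy^2},\qquad|\bar\sA|\,|\nabla_x\jy^{-r}|\lesssim R^{-r}\jy^{-r}.
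\]
By \eqref{pert} and \eqref{err}, with $C_1$ independent of $A$ and $K$,
\[
\frac{\dd}{\dd t}\int\Omega_0^2|f|^2\le\int\Big(C_1R^{-r}\big(1+A\jy^{-r}\big)-A\varpi\frac{|y|^2}{\jy^2}\Big)\Omega_0^2|f|^2+C\tau^{-1+\eta/r}.
\]
We fix $A$ large and then $L>\xi_s$ large, both independent of $K$, so that the bracket is at most $C-R^{-r}$ for $|y|\ge L$. This yields
\begin{equation}\label{low}
\frac{\dd}{\dd t}\int\Omega_0^2|f|^2\le-D_0+C\tau^{-1-2\eta/r}\|F\|_{L^2(B_L)}^2+C\tau^{-1+\eta/r}.
\end{equation}

\smallskip\noindent\textbf{Step 3}: $\dot H^K$-estimate. Take $\Omega_K=R^K\Omega$ and apply Lemma \ref{lem:comm} to \eqref{pert}. In $\frac{\dd}{\dd t}E_K$, the top-order terms that depend on $K$ form the quadratic form of the matrix
\[
2K\Big(\frac{\partial_tR+\bar\sA_i\partial_iR}R-\ell\,\partial_{|x|}\bar v_r-\partial_{|x|}(\bar z^m)\,\sS_r\Big).
\]
Where $R=\tau^{1/r}b(y)$, its extreme eigenvalues are $-2K\tau^{-1}(c_\pm'-c_\pm b'/b)$. By \eqref{damp}, it is at most $-c_2KR^{-r}$ there, with $c_2>0$ independent of $K$. Elsewhere $R\sim1$ and the matrix is bounded. Therefore
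\[
\frac{\dd E_K}{\dd t}\le(C_1-c_2K)D_K+C\sum_{j<K}D_j^{1/2}D_K^{1/2}+C\tau^{-1+\eta/r},
\]
with $C_1$ independent of $K$. For large $K$, interpolation gives $\frac{\dd}{\dd t}E_K\le C_2D_0+C\tau^{-1+\eta/r}$. Set
\[
\cE=E_K+C_2\int\Omega_0^2|f|^2\,\dd x .
\]
Since $\dd t=r\tau\,\dd s$ and $\tau^{1/r}=e^{-s}$, estimate \eqref{ap1} follows from \eqref{low}.

\smallskip\noindent\textbf{Step 4}: The interior equation. By \eqref{pert},
\[
\partial_sF-\cL F=r\tau^{1+G/r}\big(\mathcal G+(0,\cA(\rho,v))\big).
\]
On $B_L$ we have $R\sim e^{-s}$ and $\|F\|_{H^K}\lesssim e^{-\eta s}$. By \eqref{coef}, the term with $\mathcal G$ is $O(e^{-2\eta s})$ in $H^{K-2}(B_L)$. By the first estimate in \eqref{coer} and the long-range bound of Step 1, the alignment term is $O(e^{-(r-\alpha-\ell G)s})$ in the same norm. This proves \eqref{ap2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:blow}}
Take $L$ from Proposition \ref{prop:apriori}. Then take $K$ so large that this proposition applies and Lemma \ref{lem:lin} holds with $k=K-2$. Restrictions of radial $C_c^\infty(\R^N)$ fields are dense in $\mathcal X$. So there is a linear map $J$ from $\Pi\mathcal X$ to such fields with $\Pi J=\mathrm{Id}$.

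Consider the data $F(s_0)=Jp_0$, where $|p_0|\le e^{-\eta's_0}$. For small $T$, they satisfy $V_0-V_\infty\in C_c^\infty(B_\varepsilon)$, the asserted bound on $V_0$, and
\[
\cE(s_0)\lesssim e^{-2(\eta'-\eta)s_0}.
\]
Let $p(s)=\Pi F(s)$. Let $s^*=s^*(p_0)$ be the supremum of the times up to which the solution exists and
\[
\cE\le\delta_0^2,\qquad|p(s)|\le e^{-\eta's}.
\]
For $s<s^*$, Duhamel's formula, \eqref{split}, \eqref{ap2} and $\eta'<2\eta$ give $\|(1-\Pi)F\|_{\mathcal X}\lesssim e^{-\eta's}$. Hence $\|F\|_{L^2(B_L)}\lesssim e^{-\eta's}$. Since $\eta'>\eta$, integrating \eqref{ap1} gives
\[
\cE(s)\lesssim e^{-2(\eta'-\eta)s_0}+e^{-\eta s_0},
\]
which is less than $\delta_0^2/2$ for small $T$. If $s^*<\infty$, the solution thus extends beyond $s^*$ by Proposition \ref{prop:local}, and $|p(s^*)|=e^{-\eta's^*}$. At any time $s\le s^*$ with $|p|=e^{-\eta's}$, \eqref{split} and \eqref{ap2} imply
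\[
\frac{\dd}{\dd s}\big(e^{2\eta's}|p|^2\big)\ge2c_1-Ce^{-(2\eta-\eta')s}>0 .
\]
So the exit is transversal.

Suppose that $s^*(p_0)<\infty$ for all $p_0$. Then $s^*$ is continuous, and $s^*=s_0$ on the sphere $|p_0|=e^{-\eta's_0}$. The map $p_0\mapsto e^{\eta'(s^*-s_0)}p(s^*)$ retracts a closed finite-dimensional ball onto its boundary, which is impossible by Brouwer's theorem. Therefore $s^*=\infty$ for some $p_0$. (If $\Pi=0$, this holds for $p_0=0$.) For this solution, \eqref{sob} holds on $[0,T)$ and gives the remaining assertions. \qed

\subsection{Proof of Theorems \ref{thm:power} and \ref{thm:hard}}
We first exhibit an admissible profile with $\alpha<r-\ell G$ in each case.

In Theorem \ref{thm:power} (1), we have $m=1$ and $r_*=\sqrt N$. Fix $r_0\in(\alpha,\sqrt N)$. For all large $\gamma$, Proposition \ref{prop:profile} gives a profile with $r\in(r_0,\sqrt N)$, and \eqref{condition} holds because $\ell$ is small.

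In Theorem \ref{thm:hard}, we have $\ell=0$ and $r_*^2=\frac{N(\beta+1)-2}{\beta-1}$. Proposition \ref{prop:profile} applies with $r_0=\alpha$.

For Theorem \ref{thm:power} (2), we use the following result of Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG}, as recorded in \cite[Section 1.3]{CGSS} and written in our normalization. For $N=3$, $m=1$ and each $\gamma\ge\frac53$, equation \eqref{profile} has a smooth radial solution with $1<r<\frac{3+\ell}{\sqrt3+\ell}$. It satisfies the bounds on $\Phi$ in \eqref{adm}, and
\[
\tfrac1r+\ell U_r'-|Z'|>0 .
\]
The last inequality says that $c_\pm'>0$. Hence $c_+>0$ for $\xi\ge0$, and
\[
\cM'=\frac{2(c_+c_-'-c_-c_+')}{(c_+-c_-)^2}>0\qquad\text{wherever }c_-\le0 .
\]
The bound on $r$ gives $(2+\ell)G<3$, so the profile is admissible. For $\gamma>3$ we have $\ell<1$, and we set $\alpha_0=1+(1-\ell)(r-1)\in(1,2)$.

In each case we now apply Proposition \ref{prop:blow}. We have $Z(0)>0$. Also $U\not\equiv0$, since otherwise \eqref{profile} would give $GZ(0)=0$. Hence
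\[
\|u(t)\|_{L^\infty}\sim z(t,0)\sim\|z(t)\|_{L^\infty}\sim\tau^{-G/r},
\]
while $z$ has a positive lower bound. This gives the stated behavior of $\rho$ and $u$.

Finally, for both pressure laws the energy density is at most $C(1+|V|^{2+\ell})$. The initial energy is thus at most $C\varepsilon^{N-(2+\ell)G}$, which is arbitrarily small by \eqref{adm}. \qed

\appendix
\section{The unfolding of a saddle-node}
The notation here is independent of the rest of the paper. Let $f(x,z,\delta)$ be real analytic near $0$, with $f(0)=0$ and $\Gamma\triangleq f_z(0)>0$. For small $\delta>0$, consider
\begin{equation}\label{sn}
x(x+\delta)z'=f(x,z,\delta).
\end{equation}
Let $z_0(\delta)$ be the small root of $f(0,\cdot,\delta)$, and put $k(\delta)=f_z(0,z_0,\delta)/\delta$. Then $k$ increases to $\infty$ as $\delta\downarrow0$. If $k\notin\mathbb N$, there is a unique solution $z_a$ analytic at $x=0$ with $z_a(0)=z_0$. The exponent at $x=-\delta$ is negative, so there is a unique small solution $z_*$ analytic at that point.

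\begin{lemma}\label{lem:sn}
Assume that $x^2z'=f(x,z,0)$ has no analytic solution with $z(0)=0$. For small $x>0$, let $z_+$ be solutions of \eqref{sn} which depend continuously on $\delta$ and tend to $z_0$ as $x\to0$. Then there are compact intervals of $\delta$, arbitrarily close to $0$, such that:
\begin{enumerate}
\item throughout the interval, $k\notin\mathbb N$ and $z_a>z_*$ for small $x<0$;
\item for small $x>0$, $z_+-z_a$ has opposite signs at the two endpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\epsilon_0,x_0>0$ so that, for complex $|x|\le x_0$, $|z|\le2\epsilon_0$ and for $0\le\delta\le x_0$, the function $f$ is holomorphic, $|f_z-\Gamma|\le\Gamma/4$ and $|f(x,0,\delta)|\le\Gamma\epsilon_0/4$. Then
\begin{equation}\label{cone}
|f/z-\Gamma|\le\Gamma/2\qquad\text{for }|z|=\epsilon_0 .
\end{equation}
It follows that $|z_*|<\epsilon_0$ on $[-\delta,0)$. Since $f_z>0$, also $z_*\to z_0$ as $x\uparrow0$.

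\smallskip\noindent\textbf{Step 1}: For small $\delta$, the solution $z_*$ is not analytic at $0$. Suppose that it is, along a sequence $\delta\to0$. Write $\frac x{x+\delta}=e^w$, where $w=w_1+iw_2$ and $|w_2|\le\pi$. Then \eqref{sn} becomes $\delta\,\dd z/\dd w=f$, and the segment $(-\delta,0)$ corresponds to $w_2=\pm\pi$.

The solution is holomorphic with $|z_*|<\epsilon_0$ in a neighborhood of $[-\delta,0]$. This neighborhood contains $\{|w_2|\ge\pi-\sigma\}$ for some $\sigma\in(0,1)$. Let $\Omega_a$ be the complement, in the Riemann sphere of $x$, of the polygon
\[
\{|w_1|+|w_2|<a,\ |w_2|<\pi-\sigma\}.
\]
For large $a$, the set $\Omega_a$ lies in that neighborhood. Since $x=\delta/(e^{-w}-1)$, there is $A$ independent of $\delta$ such that
\[
\{|x|\le(2A)^{-1}\}\subset\Omega_{A\delta}\subset\{|x|\le x_0\}.
\]

Now decrease $a$ to $A\delta$. As long as $|z_*|\le\epsilon_0$, the solution extends holomorphically across the moving boundary, where the equation is regular. Suppose that $\max_{\Omega_a}|z_*|$ reaches $\epsilon_0$. It does so at a boundary point, say with $w_2\ge0$. Moving $w$ from there in the direction $e^{i\pi/4}$ keeps us in $\Omega_a$, and by \eqref{cone} it strictly increases $|z_*|$. This is a contradiction. For $w_2<0$ we use $e^{-i\pi/4}$.

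Hence $z_*$ is holomorphic and bounded by $\epsilon_0$ on the fixed disc $|x|<(2A)^{-1}$. By Montel's theorem, a subsequence converges to an analytic solution for $\delta=0$. The limit vanishes at $0$, contrary to our assumption.

\smallskip\noindent\textbf{Step 2}: The behavior at $x=0$. Let $z$ be a real solution for $\pm x>0$ with limit $z_0$. Continue it along half circles to a small upper half-disc, whose radius is locally uniform in $\delta$. We use the classical Briot--Bouquet expansions, see e.g.\ \cite{Hille}. If $k\notin\mathbb N$, then
\begin{equation}\label{nonres}
z=z_a+C(\pm x)^k(1+o(1)).
\end{equation}
If $k=n\in\mathbb N$, then
\begin{equation}\label{res}
z=p(x)+x^n\big(c\log(\pm x)+C+o(1)\big).
\end{equation}
Here $C\in\R$ depends on the solution. The real polynomial $p$ and the constant $c\in\R$ do not, and $z$ is analytic at $0$ if $c=0$.

By uniqueness, $\Im z$ on the opposite half-axis either vanishes identically or has a constant sign. Denote this sign by $j(z)\in\{-1,0,1\}$. If $j(z)=0$, then $z$ is single-valued by reflection. Being bounded, it is then analytic at $0$.

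\smallskip\noindent\textbf{Step 3}: Conclusion. By Step 1, $j(z_*)\ne0$. By continuity in $\delta$, it equals a constant $j_*$ for all small $\delta$.

At a resonance $k=n$, we thus have $c\ne0$. Formula \eqref{res} gives $j_*=-\operatorname{sgn}c$ and
\[
j(z_+)=(-1)^n\operatorname{sgn}c=-(-1)^nj_* .
\]
So $j(z_+)$ has opposite signs for $k$ near $n$ and for $k$ near $n+1$.

For $n<k<n+1$, formula \eqref{nonres} gives
\[
\operatorname{sgn}(z_+-z_a)=(-1)^nj(z_+),\qquad\operatorname{sgn}(z_*-z_a)=-(-1)^nj_*,
\]
for small $x>0$ and small $x<0$ respectively. Choose any large $n$ with $(-1)^n=j_*$. Then the values of $\delta$ with $n+\epsilon\le k\le n+1-\epsilon$ form the required interval, provided $\epsilon$ is small.
\end{proof}

\end{document}
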